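\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\uv}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\E}{\mathbf e}
\newcommand{\A}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\ts}{\mathsf t}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Nonlinear instability of compressible viscous vortex sheets\\ in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

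\begin{document}
\maketitle

\begin{abstract}
The viscous wave associated with a planar vortex sheet is known to be asymptotically stable for the compressible Navier--Stokes equations when the flow is periodic along the sheet. We prove that in $\R^2$ and $\R^3$ it is nonlinearly unstable, for every viscosity, every nonzero amplitude and every initial thickness. This includes the two-dimensional supersonic sheets, which are stable for the Euler equations. The shortest time in which a perturbation of size $\e$ reaches order one in $L^\infty$ is comparable to $\log^2(1/\e)$. Moreover, for a Baire generic perturbation the solution does not converge to the viscous wave. The first key point is that a sound wave, present at the initial time, excites the unstable modes of the spreading layer. The second is a passage from linear to nonlinear growth which needs no sharp bound on the non-autonomous linearized flow.
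\end{abstract}

\section{Introduction}

In dimension $d=2$ or $3$, a viscous isentropic gas obeys the Navier--Stokes (NS) equations
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv(\rho\uv)=0,\\
\p_t(\rho\uv)+\dv(\rho\uv\otimes\uv)+\nabla p(\rho)=\mu\Delta\uv+(\mu+\lambda)\nabla\dv\uv,
\end{cases}\qquad x\in\R^d,\ t>0,
\end{equation}
where $p(\rho)=\rho^\gamma$, $\gamma>1$, $\mu>0$ and $\mu+\lambda\ge0$. We write $y=x_d$. For $\mu=\lambda=0$ one obtains the Euler equations. These admit the planar vortex sheet $(\bar\rho,\operatorname{sgn}(y)\bar\uv)$, where $\bar\rho>0$ and $\bar\uv\neq0$ is orthogonal to $\E_d$. Its Mach number is
\[
M=|\bar\uv|/c_s,\qquad c_s=\sqrt{p'(\bar\rho)}.
\]
The inviscid sheet is violently unstable if $d=3$, or if $d=2$ and $M<\sqrt2$; see \cite{Miles,FM}. If $d=2$ and $M>\sqrt2$, it is linearly and, locally in time, nonlinearly stable \cite{CS1,CS2}, although resonant waves are amplified \cite{AM}.

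\textit{Viscous wave.} Viscosity spreads the sheet into the exact solution
\begin{equation}\label{profile}
\rho^{\mathsf{vs}}=\bar\rho,\qquad \uv^{\mathsf{vs}}=\erf\Big(\frac y2\sqrt{\frac{\bar\rho}{\mu(t+\Lambda)}}\Big)\bar\uv
\end{equation}
of \eqref{NS}, where $\Lambda>0$ fixes the initial thickness. Huang, Xin, Xu and Yuan \cite{HXXY} proved that, for large $\Lambda$, this wave is asymptotically stable in $L^\infty$ on $\T^{d-1}\times\R$, whatever its amplitude. Yuan and Zhao \cite{YZ} treated arbitrary $\Lambda$ and a class of large perturbations at small Mach number. Both proofs use the Poincar\'e inequality along the sheet. For weak contact waves without shear, Huang, Li, Wu and Xu \cite{HLWX} recently removed the periodicity and proved stability in $\R^3$. It is natural to ask whether viscosity also stabilizes vortex sheets in the whole space.

We show that it never does. The Reynolds number of the layer \eqref{profile} grows like $\sqrt t$. The dangerous waves are those longer than the layer is thick. A periodic domain eventually contains none of them, while the whole space contains them at all times. Such waves can grow even when $M>\sqrt2$. For the steady inviscid $\tanh$ layer this was found by Blumen, Drazin and Billings \cite{BDB} and Drazin and Davey \cite{DD}, and it was recently proved by Wang, Wang, Wu and Zhang \cite{WWWZ}. The last paper also treats general monotone layers for $M<\sqrt2$, and it notes that for $M\ge\sqrt2$ the sign of a profile-dependent integral is decisive. We determine this sign for the error function, and we locate all eigenvalues whose growth rate is comparable to the largest one.

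Spectral instability of the frozen profiles does not settle the question. Grenier's method \cite{Grenier} (see also \cite{Paddick}) starts from a most unstable mode at high Reynolds number and stops before the profile has changed. Here the viscosity and the initial time are fixed, and the thickness of the layer changes by an unbounded factor before a small perturbation becomes visible. Two difficulties arise.

First, it is not clear that the unstable modes present at a late time can be reached from $t=0$. We solve the adjoint problem backward from such a mode and show that it cannot lose its growth on the way to $t=0$, because it radiates sound. By duality, a suitable sound wave is amplified by a factor $e^{c\sqrt t}$. The excitation of shear layers by sound is a classical physical mechanism \cite{Tam}. Our proof uses a propagation of smallness for a Laplace transform, in the spirit of quantitative unique continuation for waves \cite{Robbiano}.

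Second, this solution need not be the fastest growing one, so its harmonics may overtake it. As in \cite{Grenier}, we expand to high order in the amplitude. We then choose the time and the amplitude by looking at all Taylor coefficients together. A polynomial with one large coefficient cannot be small on a whole interval, so it does not matter which coefficient dominates.

To state the results, write
\[
w=(\phi,\zeta)=(\rho-\bar\rho,\uv-\uv^{\mathsf{vs}}),\qquad \|w\|_\infty=\max\{\|\phi\|_{L^\infty}/\bar\rho,\ \|\zeta\|_{L^\infty}/c_s\}.
\]
By the standard local theory (see e.g.\ \cite{MN}), each $w_0\in H^3$ with $\inf(\bar\rho+\phi_0)>0$ generates a unique maximal solution $w\in C([0,T_{\max});H^3)$, with $\zeta\in L^2_{\rm loc}([0,T_{\max});H^4)$ and positive density. For a threshold $\delta_0>0$, define the \textit{transition time}
\[
\Tc(w_0)=\sup\{t<T_{\max}:\ \|w(\tau)\|_\infty<\delta_0\ \text{ for }0\le\tau\le t\}.
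\]

\begin{Thm}\label{Thm1}
Let $d\in\{2,3\}$, and let $\gamma,\mu,\lambda,\bar\rho,\bar\uv,\Lambda$ be arbitrary as above. There exist $\delta_0,C>0$ such that the following holds for every integer $m\ge3$ and all sufficiently small $\e>0$.
\begin{itemize}
\item[1)] If $\|w_0\|_{H^3(\R^d)}\le\e$, then $\Tc(w_0)\ge C^{-1}\log^2(1/\e)$.
\item[2)] There exists $w_0\in C_c^\infty(\R^d)$ with $\|\langle x\rangle^mw_0\|_{H^m(\R^d)}\le\e$ such that
\[
\Tc(w_0)\le C\log^2(1/\e),\qquad \Tc(w_0)<T_{\max},\qquad \|w(\Tc(w_0))\|_\infty=\delta_0.
\]
\end{itemize}
\end{Thm}

The instability is also typical, and it is not a transient effect.

\begin{Thm}\label{Thm2}
In the setting of Theorem \ref{Thm1}, let $X$ be $H^m(\R^d)$ with $m\ge3$, or the Schwartz space. There is a dense $G_\delta$ set $\mathcal G\subset X$ such that, for every $w_0\in\mathcal G$ with $\inf(\bar\rho+\phi_0)>0$, at least one of the following holds:
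\[
T_{\max}<\infty,\qquad \limsup_{t\to\infty}\|w(t)\|_\infty\ge\tfrac12,\qquad \limsup_{t\to\infty}\|u_d(t)\|_{L^\infty}\ge\delta_0c_s.
\]
In particular, none of these solutions converges to the viscous wave in $L^\infty$.
\end{Thm}

\begin{Cor}\label{Cor}
Fix $d,\gamma,\bar\rho,\bar\uv$ and the ratio $\lambda/\mu$. There exist $\delta_0,c,C>0$ such that the following holds for every $m\ge3$ and all sufficiently small $\mu$.
\begin{itemize}
\item[1)] On $\R^d$, let $\mu\le\Lambda\le c$. Every $w_0$ with $\|w_0\|_{H^3}\le e^{-C/\sqrt\mu}$ has $\Tc(w_0)>1$. Some $w_0\in C_c^\infty$ with $\|w_0\|_{H^m}\le e^{-c/\sqrt\mu}$ has $\Tc(w_0)\le1$.
\item[2)] On $(\R/\mathbb Z)^{d-1}\times\R$, let $\bar\uv$ be parallel to $\E_1$ and $\mu\le\Lambda\le c/\mu$. Some $w_0\in C_c^\infty$ with $\|w_0\|_{H^m}\le e^{-c/\mu}$ has $\Tc(w_0)<\infty$.
\end{itemize}
\end{Cor}

\begin{Rem}
The results cover $d=2$ and $M>\sqrt2$, where the inviscid sheet is stable. Part 2) of the corollary complements \cite{HXXY}: unless $\Lambda\gtrsim1/\mu$, the basin of the periodic stability theorem is exponentially small in the Reynolds number.
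\end{Rem}

\begin{Rem}
The data in Theorem \ref{Thm1}, 2) are supported in a ball of radius $O(\log^2(1/\e))$. We do not treat data supported in a fixed ball. The deviation is detected on the scale of the layer thickness, so Corollary \ref{Cor} does not exclude convergence to the vortex sheet in $L^p_{\rm loc}$, $p<\infty$, as $\mu\to0$.
\end{Rem}

\textit{Notations.}
\begin{itemize}
\item $\langle x\rangle=(1+|x|^2)^{1/2}$. For functions of $y$, $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the Hermitian product of $L^2(\R)$. The bilinear pairing is $\langle f,g\rangle=\int f\cdot g\,dy$, and $\top$ denotes the transpose with respect to it.
\item $|f|_*=\|\langle y\rangle^{-1}f\|_{H^{-1}(\R)}$. Weak convergence in $L^2(\R)$ implies convergence in this norm, and $|\p_yf|_*\lesssim\|f\|$.
\item For functions on $\R^d$, $[f]^2=\int_{\R^d}e^{-\langle x\rangle}|f|^2dx$.
\item Constants in $\lesssim$, $\gtrsim$, $\sim$ may depend on all fixed parameters, but not on the small parameter $\nu$ introduced below.
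\end{itemize}

\textbf{Outline of the paper.} Section \ref{Sec2} rescales the problem and states the central result, Theorem \ref{Thm-key}. Section \ref{Sec3} proves the linear growth. Section \ref{Sec4} constructs the ansatz and proves Theorem \ref{Thm-key}, from which the main results are deduced in Section \ref{Sec5}. The appendices contain the spectral analysis and a continuation criterion.

\section{Reformulated Problems}\label{Sec2}

We measure density, velocity, length and time in the units $\bar\rho$, $c_s$, $\mu/(\bar\rho c_s)$ and $\mu/(\bar\rho c_s^2)$, and rotate the axes. In these \textit{normalized variables}, $\bar\rho=\mu=1$, $p=\rho^\gamma/\gamma$ and $\bar\uv=M\E_1$. Set $b=(\mu+\lambda)/\mu\ge0$ and $\Lc=\Delta+b\nabla\dv$.

To study waves of length $2\pi/\nu$, with $\nu$ small, we use the \textit{rescaled variables} $(\nu x,\nu t)$ and call them $(x,t)$ again. The viscosity becomes $\nu$, and the wave becomes $(1,U\E_1)$, where
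\[
U(y,t)=M\erf\big(y/h(t)\big),\qquad h(t)=2\sqrt{\nu t+\nu^2\Lambda}.
\]
Let $\ts(r)$ be the time at which $h=r$. For $t\le t'$,
\begin{equation}\label{int-h}
\int_t^{t'}\frac{d\tau}{h}=\frac{h(t')-h(t)}{2\nu}\le\frac{2(t'-t)}{h(t')}.
\end{equation}
We fix $\Lambda_*>0$ and allow every $\Lambda$ such that
\begin{equation}\label{stand}
\Lambda\ge\Lambda_*,\qquad h(0)\le h_\flat.
\end{equation}
Here $h_\flat=\frac12\min\{h_0,h_*\}$, where $h_0$ and $h_*$ are constants fixed in Sections \ref{Sec-sound} and \ref{Sec4}. All estimates are uniform in such $\Lambda$. Note that $h\gtrsim\nu$.

The perturbation solves
\begin{equation}\label{pert}
\p_tw=\mathbf A(t)w+\mathbf N(t,w),
\end{equation}
where, with $\rho=1+\phi$,
\begin{align*}
\mathbf Aw&=-U\p_1w-\Big(\dv\zeta,\ \nabla\phi+(U_y\zeta_d+\nu U_{yy}\phi)\E_1-\nu\Lc\zeta\Big),\\
\mathbf N&=-\Big(\dv(\phi\zeta),\ \zeta\cdot\nabla\zeta+\big(\tfrac{p'(\rho)}\rho-1\big)\nabla\phi+\tfrac{\nu\phi}\rho\Lc\zeta-\tfrac{\nu\phi^2}{\rho}U_{yy}\E_1\Big).
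\end{align*}

\begin{Thm}\label{Thm-key}
There exist positive constants $h_\flat,h_1,a,L,\delta_1$ with the following property. For all small $\nu$ and all $\Lambda$ satisfying \eqref{stand}, there are a time $t_*$ with $\nu^{-1}\lesssim t_*\le h_1^2/(4\nu)$ and a smooth function $g(x_1,y)$, which is $2\pi$-periodic in $x_1$, is supported in $0\le y\le L/\nu$, and satisfies
\[
\|g\|_{W^{m,\infty}}\le C_me^{-a/(5\nu)}\qquad\text{for all }m.
\]
Let $K\ge2$, and let $w$ be an $H^3$ solution of \eqref{pert} on $[0,t_*]$, on $\R^d$ or periodic along the sheet, such that
\begin{itemize}
\item[i)] $|w(x,0)-g(x)|\le e^{-L/\nu}$ for $|x|\le L/\nu$;
\item[ii)] $K^{-1}\le\rho\le K$ and $|\zeta|\le K$ for $t\le K\nu$;
\item[iii)] $\frac12\le\rho\le2$ and $|\zeta|\le2$ for $t\ge K\nu$.
\end{itemize}
If $\nu\le\nu_0(K)$, then $\|\zeta_d(t_*)\|_{L^\infty}\ge\delta_1$.
\end{Thm}

All functions constructed below depend only on $(x_1,y)$ and have $\zeta=u\E_1+v\E_d$. On $e^{inx_1}(\phi,u,v)(y)$, the operator $\mathbf A$ acts as
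\[
A_n(t)w=-inUw-\big(inu+v_y,\ in\phi+U_yv+\nu U_{yy}\phi,\ \phi_y\big)+\nu\big(0,\Lc_n(u,v)\big),
\]
where $\Lc_n$ is $\Lc$ with $\p_1$ replaced by $in$. For $n=1$ we move with the upper stream and put $\A(t)=A_1(t)+iM$. The corresponding inviscid operator with frozen thickness $h$ is
\[
\A_hw=-i(U-M)w-\big(iu+v_y,\ i\phi+U_yv,\ \phi_y\big),\qquad U=M\erf(y/h).
\]
It is a bounded perturbation of a skew-adjoint operator, so it generates a group on $L^2(\R)$. The next two lemmas are proved in the appendices.

\begin{Lem}\label{Lem-spec}
There exist $h_1\in(0,1)$ and $\sigma_*>0$ with the following property. Put
\[
\sigma(h)=\sigma_*\ \text{ if }M<\sqrt2,\qquad \sigma(h)=\sigma_*h^{1/3}\ \text{ if }M=\sqrt2,\qquad \sigma(h)=\sigma_*h\ \text{ if }M>\sqrt2.
\]
For $0<h\le h_1$, the operator $\A_h$ has an eigenvalue $s$ with $\re s\ge\frac12\sigma(h)$, and every such eigenvalue satisfies
\[
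\tfrac45\sigma(h)\le\re s\le\tfrac32\sigma(h).
\]
If $M\ge\sqrt2$, it also satisfies $\im s\in[\omega_1,\omega_2]$, where $1<\omega_1<\omega_2$ are independent of $h$.
\end{Lem}

\begin{Lem}\label{Lem-cont}
There exists $\delta_2=\delta_2(d,\gamma,b)>0$ such that an $H^3$ solution, on $\R^d$ or on $(\R/\ell\mathbb Z)^{d-1}\times\R$, with $\|w\|_\infty\le\delta_2$ on $[0,T_{\max})$ has $T_{\max}=\infty$.
\end{Lem}

From now on $T=\ts(h_1)\le h_1^2/(4\nu)$, and all times lie in $[0,T]$.

\section{Linear Estimates}\label{Sec3}

The goal of this section is the following result.

\begin{Prop}\label{Prop-lin}
There exist $a\in(0,1]$ and $L_1>0$ such that, for all small $\nu$, there is a smooth $g_1(y)$, supported in $[1,2L_1/\nu]$, with $\|g_1\|_{H^m}\le C_m\nu^{-1/2}$ for all $m$, for which the solution of $\p_tw=A_1(t)w$, $w(0)=g_1$, satisfies
\[
\|w(T)\|\ge e^{a/(2\nu)}.
\]
\end{Prop}

\subsection{Energy Estimates}

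We consider the forward equation $\p_tw=A_n(t)w+f$ and the adjoint equation
\begin{equation}\label{adj}
\p_tz=-\A(t)^\top z,
\end{equation}
which is solved backward in time. The forward equation satisfies
\begin{equation}\label{energy}
\tfrac12\tfrac d{dt}\|w\|^2+\nu\|(u_y,v_y)\|^2\le-\re(U_yv+\nu U_{yy}\phi,u)+\re(f,w).
\end{equation}
The same inequality, with time reversed and $f=0$, holds for the components of $z$. Fix $C_0$ such that $|U_y|+\nu|U_{yy}|\le2C_0/h$.

\begin{Lem}\label{Lem-crude}
For $t\le t'$, $k>0$ and $m\ge0$,
\begin{align}
\|z(t)\|&\le e^{C_0(h(t')-h(t))/\nu}\|z(t')\|\le e^{4C_0(t'-t)/h(t')}\|z(t')\|,\label{crude}\\
\|e^{k|y|}z(t)\|&\le e^{C_k/\nu}\|e^{k|y|}z(T)\|,\label{weight}\\
\|w(t)\|_{H^m}&\le C_{n,m}\nu^{-C_m}\Big(e^{C_0h(t)/\nu}\|w(0)\|_{H^m}+\int_0^te^{C_0(h(t)-h(\tau))/\nu}\|f\|_{H^m}d\tau\Big).\label{crude-m}
\end{align}
\end{Lem}

\begin{proof}
The first bound follows from \eqref{energy} and \eqref{int-h}. Inserting the weight $e^{k\langle y\rangle}$ adds only a constant to the growth rate, and $T\le1/\nu$. This gives \eqref{weight}. The commutator of $\p_y^m$ with $A_n$ has order $m-1$, and its coefficients are bounded by a power of $\nu^{-1}$. Hence \eqref{crude-m} follows by induction on $m$.
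\end{proof}

The next lemma shows that exponential growth can only come from a compact part of the solution.

\begin{Lem}\label{Lem-comp}
Fix $n$, $m$, $h_0>0$ and $\alpha>0$. If $\nu$ is small and $h\ge h_0$ on $[t,t']$, then
\begin{align}
\|w(t')\|^2&\lesssim e^{\alpha(t'-t)}\|w(t)\|^2+\int_t^{t'}e^{\alpha(t'-\tau)}\big(|w|_*^2+\|f\|^2\big)d\tau,\label{comp}\\
\|w(t')\|_{H^m}^2&\lesssim e^{\alpha(t'-t)}\|w(t)\|_{H^m}^2+\int_t^{t'}e^{\alpha(t'-\tau)}\big(\|e^{-|y|}v\|^2+\|f\|_{H^m}^2\big)d\tau.\label{comp-m}
\end{align}
Estimate \eqref{comp} also holds for \eqref{adj} with time reversed, and for the groups generated by $\A_h$ and $\A_h^\top$.
\end{Lem}

\begin{proof}
Let $J=\p_y(\ell^2-\p_y^2)^{-1}$, with $\ell$ so large that
\[
\mathcal F=\|w\|^2+2\re(U_yJ\phi,u)\in\big[\tfrac12\|w\|^2,\,2\|w\|^2\big].
\]
We have $J\p_y=-1+\ell^2(\ell^2-\p_y^2)^{-1}$. Therefore the term $-v_y$ in $\p_t\phi$ contributes $2\re(U_yv,u)$ to $\mathcal F'$, which cancels the corresponding term from \eqref{energy}.

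Every other term without $\nu$ or $f$ contains $U_yJ$ or $U_y(\ell^2-\p_y^2)^{-1}$. It is thus bounded by $\|\mathsf Kw\|\,\|w\|$, where $\mathsf K$ is a compact operator depending continuously on $h\in[h_0,h_1]$. By compactness, $\|\mathsf Kw\|\le\delta\|w\|+C_\delta|w|_*$ for any $\delta>0$. The terms containing $\nu$, including the one with $\p_tU_y=\nu U_{yyy}$, are bounded by $C\nu\|w\|(\|w\|+\|(u_y,v_y)\|)$. After using the dissipation, we obtain
\[
\mathcal F'\le\alpha\mathcal F+C(|w|_*^2+\|f\|^2),
\]
which gives \eqref{comp}. For the transposed operators, $v_y$ enters the first equation with the opposite sign, and we change the sign of $J$.

For $m=0$, \eqref{comp-m} follows from \eqref{energy} and $|U_y|\lesssim e^{-|y|}$. For $m\ge1$, apply \eqref{comp} to $\p_y^mw$. The commutator and $|\p_y^mw|_*$ are bounded by $C\|w\|_{H^{m-1}}$, which is estimated by the case $m-1$ with $\alpha/2$ in place of $\alpha$.
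\end{proof}

Apply \eqref{comp} to weakly null sequences. It shows that the essential norms of $e^{t\A_h}$ and $e^{t\A_h^\top}$ are $O(e^{\alpha t})$, $t\ge0$, for every $\alpha>0$. By the theory of quasi-compact semigroups \cite[Theorem V.3.1]{EN}, the following then holds for each $\beta>0$. The spectrum in $\{\re s\ge\beta\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, which are the same for $\A_h$ and $\A_h^\top$. On the complementary spectral subspace, the growth bound is less than $\beta$.

\subsection{Estimates of the Adjoint Solution}

By Lemma \ref{Lem-spec}, we can fix $\psi$ with
\[
\A_{h_1}^\top\psi=s_1\psi,\qquad \|\psi\|=1,\qquad \re s_1\ge\tfrac45\sigma(h_1).
\]
From now on, $z$ is the solution of \eqref{adj} with $z(T)=\psi\,\mathbf 1_{\{|y|\le\nu^{-1/2}\}}$. We let $0<h_0\le h_1/2$, assume $h(0)\le h_0/2$, and put $T_0=\ts(h_0)$. Limits are taken along sequences $\nu\to0$, and we pass to subsequences freely.

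\begin{Lem}\label{Lem-limit}
Suppose that $\hat t\ge T_0$, $T-\hat t\to\infty$ and $h(\hat t)\to h_\infty$. Suppose also that $Z_\nu(\tau)=z(\hat t+\tau)/\|z(\hat t)\|$ satisfies $\limsup\|Z_\nu(\tau)\|\le Ce^{-\beta\tau}$ for all $\tau\ge0$ and some $\beta>0$. Then $Z_\nu$ converges weakly in $L^2$, locally uniformly in $\tau\in\R$, to
\[
Z(\tau)=\exp(-\tau\A_{h_\infty}^\top)Z(0).
\]
Moreover, $Z(0)$ is a nonzero finite sum of generalized eigenvectors with $\re s\ge\beta$.
\end{Lem}

\begin{proof}
By \eqref{crude}, $Z_\nu$ is bounded on compact intervals, and by the equation it is weakly equicontinuous. The limit is a weak solution of the frozen inviscid equation, so it is given by the group. Estimate \eqref{comp} with $\alpha=\beta$ gives, in the limit,
\[
1\lesssim e^{-\beta\ell}+\int_0^\ell e^{\beta\tau}|Z(\tau)|_*^2\,d\tau\qquad\text{for all }\ell>0.
\]
Hence $Z\ne0$. Finally, $Z(0)=\exp(\tau\A_{h_\infty}^\top)Z(\tau)$ and $\|Z(\tau)\|\le Ce^{-\beta\tau}$. Letting $\tau\to\infty$, we see that the component of $Z(0)$ in the complementary spectral subspace vanishes.
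\end{proof}

\begin{Lem}\label{Lem-two}
For small $\nu$ and $T_0\le t\le t'\le T$, with constants depending on $h_0$,
\begin{equation}\label{two}
\exp\Big(\frac34\int_t^{t'}\sigma(h)\,d\tau\Big)\|z(t')\|\lesssim\|z(t)\|\lesssim\exp\Big(2\int_t^{t'}\sigma(h)\,d\tau\Big)\|z(t')\|.
\end{equation}
\end{Lem}

\begin{proof}
For the upper bound, put $n(t)=\exp(-2\int_t^T\sigma)\|z(t)\|$. If the bound fails, then $n(t')/n(t)\to0$ along a sequence. Let $\hat t$ maximize $n$ on $[t,t']$. By \eqref{crude}, $t'-\hat t\to\infty$. Lemma \ref{Lem-limit} then produces an eigenvalue with $\re s\ge2\sigma(h_\infty)$, contrary to Lemma \ref{Lem-spec}.

For the lower bound, put $n(t)=\exp(-\frac34\int_t^T\sigma)\|z(t)\|$. Suppose that $n(t)/n(t')\to0$, and let $\hat t$ maximize $n$ on $[t,T]$.

Assume first that $T-\hat t\to\infty$. Lemma \ref{Lem-limit} applies with $\beta=\frac34\sigma(h_\infty)$. If $\hat t-t\to\tau_0<\infty$, then $Z(-\tau_0)=0$, which is impossible for a group. If $\hat t-t\to\infty$, then $\|Z(\tau)\|\le e^{-\beta\tau}$ for all $\tau\in\R$. This forces an eigenvalue with $\re s=\beta$, contrary to Lemma \ref{Lem-spec}.

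Assume next that $T-\hat t$ is bounded. Then $n\lesssim1$ on $[t,T]$ and $n(t)\to0$. On the other hand, $z(T-\tau)\rightharpoonup e^{s_1\tau}\psi$ locally uniformly in $\tau\ge0$, so that $\liminf n(T-\tau)\ge e^{\sigma(h_1)\tau/20}$. This contradicts $n\lesssim1$ if $T-t\to\infty$, and it contradicts $n(t)\to0$ if $T-t$ is bounded.
\end{proof}

Put $a=\min\{1,\frac38\int_{h_1/2}^{h_1}h\,\sigma(h)\,dh\}$, which does not depend on $h_0$. Since $dt=h\,dh/(2\nu)$, \eqref{two} and \eqref{crude} give
\begin{equation}\label{Zs}
\mathsf Z:=\|z(T_0)\|\gtrsim e^{a/\nu},\qquad \|z(t)\|\le e^{C_0h_0/\nu}\,\mathsf Z\quad\text{for }t\le T_0.
\end{equation}

\subsection{Excitation by Sound Waves}\label{Sec-sound}

On $[0,T_0]$ the layer is very thin, and we have no lower bound on $z$ there. We obtain one at $t=0$ by testing $z$ against the sound waves of the upper stream.

\begin{proof}[Proof of Proposition \ref{Prop-lin}]
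\textit{Step 1. Sound waves.} Put $\tilde\nu=(1+b)\nu$. For $\re s\ge0$ define
\[
\kappa(s)=\Big(1+\frac{s^2}{1+\tilde\nu s}\Big)^{1/2},\qquad E_s(y)=e^{\kappa(s)y}\Big(-\frac s{1+\tilde\nu s},\ i,\ \kappa(s)\Big).
\]
The radicand avoids $(-\infty,0]$, because for $r\ge1$ the roots of $s^2+\tilde\nu rs+r$ have negative real part. Thus the principal branch is analytic, and $|\kappa|\le\langle s\rangle$. A direct computation shows that $\A E_s=sE_s$ when $U$ is replaced by the constant $M$.

Fix $\omega_0>1$, with $\omega_0<\omega_1$ if $M\ge\sqrt2$. Since $|\kappa(i\omega)^2+\omega^2-1|\le\tilde\nu|\omega|^3$, there is $C_1$ such that
\begin{equation}\label{rek}
0\le\re\kappa(i\omega)\le C_1\nu\omega^2\qquad\text{for }|\omega|\ge\omega_0.
\end{equation}
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ for $y\le1$ and $\chi=1$ for $y\ge2$. Put
\[
R_s(t)=(\A(t)-s)(\chi E_s).
\]
For $y\ge1$ and $h\le1$ we have $|U-M|+|U_y|+|U_{yy}|\lesssim e^{-y^2/2}$. Hence $R_s(t)$ is analytic in $s$ with values in $L^2$, and $\|R_s(t)\|\lesssim e^{2|s|^2}$.

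By \eqref{weight}, $\|e^{(C_1+1)|y|}z(t)\|\le e^{L_1/\nu}$ for a constant $L_1$ independent of $h_0$. Put $B=2C_1L_1+4$ and
\[
g^\omega(y)=e^{-B\omega^2}\chi(y)\big(1-\chi(\nu y/L_1)\big)E_{i\omega}(y),\qquad \omega_0\le|\omega|\le\nu^{-1/2}.
\]
By \eqref{rek}, $\|g^\omega\|_{H^m}\le C_m\nu^{-1/2}$. If $\p_tw=\A w$, then $\langle w,z\rangle$ is constant in time. Since $\|z(T)\|\le1$, it suffices to find $\omega$ with $|\langle g^\omega,z(0)\rangle|\ge e^{a/(2\nu)}$. Suppose, to the contrary, that along a sequence $\nu\to0$
\begin{equation}\label{contra}
|\langle g^\omega,z(0)\rangle|<e^{a/(2\nu)}\qquad\text{for all }\omega_0\le|\omega|\le\nu^{-1/2}.
\end{equation}

\textit{Step 2. Propagation of smallness.} Define
\[
G(s)=e^{Bs^2}\int_0^Te^{st}\langle R_s(t),z(t)\rangle\,dt.
\]
For $\beta>0$, to be chosen, let $\mathsf S=T\max_{[0,T]}e^{2\beta t}\|z(t)\|\ge\mathsf Z$. Then
\begin{equation}\label{G-up}
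|G(s)|\lesssim\mathsf S\,e^{-2(\im s)^2}\qquad\text{for }0\le\re s\le2\beta.
\end{equation}
Let $s=i\omega$ with $\omega_0\le|\omega|\le\nu^{-1/2}$. Then $\re\kappa\le C_1$, and the weighted bound on $z$ justifies the identity
\[
\tfrac d{dt}\big(e^{st}\langle\chi E_s,z\rangle\big)=-e^{st}\langle R_s,z\rangle.
\]
The same bound shows that $e^{-B\omega^2}\langle\chi E_s,z(0)\rangle=\langle g^\omega,z(0)\rangle+O(1)$. The term at $t=T$ is $O(e^{(C_1+1)/\sqrt\nu})$, by the support of $z(T)$. Therefore \eqref{contra} and \eqref{Zs} give
\[
|G(i\omega)|\lesssim\mathsf S\,e^{-a/(2\nu)}.
\]
By \eqref{G-up} and $a\le1$, this also holds for $|\omega|\ge\nu^{-1/2}$.

Let $\vartheta(\omega)$ be the harmonic measure of $\{i\omega':|\omega'|\ge\omega_0\}$ in the strip $0<\re s<2\beta$, seen from $\beta+i\omega$. It has a positive lower bound depending on $\beta$. By symmetry, $\vartheta(\omega)\ge\frac14$ for $\omega\ge\omega_0$, whatever $\beta$ is. The two-constants theorem \cite{Ransford} gives $|G(\beta+i\omega)|\lesssim\mathsf S\,e^{-\vartheta(\omega)a/(2\nu)}$. Taking the geometric mean with \eqref{G-up},
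\begin{equation}\label{G-small}
|G(\beta+i\omega)|\lesssim\mathsf S\,e^{-\vartheta(\omega)a/(4\nu)}e^{-\omega^2}.
\end{equation}

\textit{Step 3. Choice of the parameters.} We choose $\beta$, then $h_0$, together with a function $\Phi(\omega)$ and a time $\hat t\ge T_0$ with $T-\hat t\to\infty$, so that
\begin{equation}\label{small}
e^{-\beta\hat t}\int_\R|\Phi(\omega)G(\beta+i\omega)|\,d\omega=o(\|z(\hat t)\|).
\end{equation}
We also need the kernel
\[
\mathcal K(\tau,t)=\int_\R\Phi(\omega)e^{Bs^2+s\tau}R_s(t)\,d\omega,\qquad s=\beta+i\omega,
\]
and the function $Z_\nu$ of Lemma \ref{Lem-limit} to satisfy, for each fixed $\tau_0$,
\begin{equation}\label{dom}
\|\mathcal K(\tau-\tau_0,\hat t+\tau)\|\,\|Z_\nu(\tau)\|\lesssim\langle\tau\rangle^{-2}\qquad\text{whenever }\hat t+\tau\in[0,T].
\end{equation}

\textit{Case $M<\sqrt2$.} Take $\beta=\sigma_*/4$, $\Phi=1$ and $\hat t=T_0$. By \eqref{two} and \eqref{Zs},
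\[
\mathsf S\lesssim T\,e^{2\beta T_0+C_0h_0/\nu}\,\mathsf Z.
\]
Since $T_0\le h_0^2/(4\nu)$, \eqref{G-small} implies \eqref{small} once $h_0$ is small. Moving the line of integration gives $\|\mathcal K(\tau,t)\|\le C_{\beta'}e^{\beta'\tau}$ for every $\beta'>0$. Moreover, $\|Z_\nu(\tau)\|\lesssim e^{-3\beta\tau}$ for $\tau\ge0$ by \eqref{two}, and $\|Z_\nu(\tau)\|\le e^{4C_0|\tau|/h_0}$ for $\tau\le0$ by \eqref{crude}. This proves \eqref{dom}.

\textit{Case $M\ge\sqrt2$.} Take $\Phi\in C_c^\infty(\omega_0,\infty)$ equal to $1$ on $[\omega_1,\omega_2]$. Take $\beta$ so small that $\beta\le\frac12\sigma(h_1/2)$ and $2\beta T\le a/(64\nu)$. Let $\hat t$ maximize $e^{\beta t}\|z(t)\|$ on $[0,T]$. By the lower bound in \eqref{two}, $\hat t\le\ts(h_1/2)+O(1)$, so $T-\hat t\to\infty$.

Define $h_2$ by $\sigma(h_2)=\beta/4$, and let $h_0\le h_2/2$ and $T_2=\ts(h_2)\ge h_2^2/(8\nu)$. The upper bound in \eqref{two} gives
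\[
e^{\beta T_2}\|z(T_2)\|\gtrsim e^{\beta T_2/2}\,\mathsf Z,
\]
while $e^{\beta t}\|z(t)\|\le e^{\beta T_0+C_0h_0/\nu}\mathsf Z$ for $t\le T_0$. Hence $\hat t>T_0$ if $h_0$ is small. If in addition $C_0h_0\le a/64$, then $\mathsf S\lesssim Te^{a/(32\nu)}\mathsf Z$. Now \eqref{small} follows from \eqref{G-small}, since $\vartheta\ge\frac14$ on the support of $\Phi$ and $e^{\beta\hat t}\|z(\hat t)\|\ge\mathsf Z$.

By the choice of $\hat t$, $\|Z_\nu(\tau)\|\le e^{-\beta\tau}$. Two integrations by parts in $\omega$, with Cauchy's estimates for $R_s$, give $\|\mathcal K(\tau,t)\|\lesssim e^{\beta\tau}\langle\tau\rangle^{-2}$. This proves \eqref{dom}.

\textit{Step 4. Passage to the limit.} In both cases, \eqref{two} shows that Lemma \ref{Lem-limit} applies with the rate $\frac34\sigma(h_\infty)$. Let $Z$ be the limit. Let $R^\infty_s$ and $\mathcal K^\infty$ be defined as before, with $\nu=0$ and $h=h_\infty$. By Fubini's theorem,
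\[
\int_\R\Phi(\omega)e^{-s(\hat t+\tau_0)}G(s)\,d\omega=\int_0^T\langle\mathcal K(t-\hat t-\tau_0,t),z(t)\rangle\,dt,\qquad s=\beta+i\omega.
\]
Divide by $\|z(\hat t)\|$. By \eqref{small}, \eqref{dom} and dominated convergence,
\[
\int_\R\langle\mathcal K^\infty(\tau),Z(\tau+\tau_0)\rangle\,d\tau=0\qquad\text{for all }\tau_0\in\R.
\]
The translates of $Z$ span a nonzero finite-dimensional space which is invariant under $\p_\tau$. This space contains a function $e^{-s_0\tau}\psi_0$, with
\[
\psi_0\ne0,\qquad \A_{h_\infty}^\top\psi_0=s_0\psi_0,\qquad \re s_0\ge\tfrac34\sigma(h_\infty).
\]
If $M\ge\sqrt2$, then $\|Z(\tau)\|\le e^{-\beta\tau}$ on $\R$ forces $\re s_0=\beta$, and Lemma \ref{Lem-spec} gives $\Phi(\im s_0)=1$. If $M<\sqrt2$, we move the line in $\mathcal K^\infty$ to $\re s=\re s_0$. In both cases, Fourier inversion yields
\[
0=\int_\R e^{-s_0\tau}\langle\mathcal K^\infty(\tau),\psi_0\rangle\,d\tau=2\pi e^{Bs_0^2}\langle R^\infty_{s_0},\psi_0\rangle.
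\]

\textit{Step 5. Every unstable mode radiates.} Write $\psi_0=(\phi,u,v)$, $q=s_0+i(U-M)$ and $\kappa=(1+s_0^2)^{1/2}$. The eigenvalue equation reads
\[
u=-i\phi/q,\qquad \phi_y=qv-iU_y\phi/q,\qquad v_y=(q+q^{-1})\phi.
\]
As $y\to+\infty$, the coefficients converge at a Gaussian rate. The limiting matrix has eigenvalues $\pm\kappa$, with $\re\kappa>0$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, a nonzero $L^2$ solution satisfies
\[
e^{\kappa y}(\phi,v)\to\ell\,(s_0,-\kappa)\qquad\text{with }\ell\ne0.
\]
For $\nu=0$ we have $E_{s_0}=e^{\kappa y}(-s_0,i,\kappa)$. Integration by parts on $(-\infty,y)$ leaves only a boundary term, so
\[
\langle R^\infty_{s_0},\psi_0\rangle=-\lim_{y\to+\infty}e^{\kappa y}(\kappa\phi-s_0v)=-2s_0\kappa\ell\ne0.
\]
This contradicts Step 4. Hence \eqref{contra} fails for all small $\nu$, and we take $g_1=g^\omega$ for a suitable $\omega$.
\end{proof}

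\section{Construction of Ansatz}\label{Sec4}

Let $w_1$ solve $\p_tw_1=\mathbf Aw_1$ with $w_1(0)=\re(e^{ix_1}g_1)$. For $j\ge2$, let $w_j$ solve
\[
\p_tw_j=\mathbf Aw_j+f_j,\qquad w_j(0)=0,
\]
where $f_j$ is the coefficient of $\e^j$ in the Taylor expansion of $\mathbf N(t,\sum_{i<j}\e^iw_i)$. Each $w_j$ is a trigonometric polynomial in $x_1$ of degree at most $j$. Each term of $f_j$ is a product of derivatives, of order at most two, of functions $w_i$ whose indices add up to $j$. Sobolev norms of the $w_j$ are taken on $(\R/2\pi\mathbb Z)\times\R$, and $v_j$ denotes the normal velocity of $w_j$. Put
\[
\alpha=\frac a{2h_1^2},\qquad h_*=\min\Big\{\frac a{20C_0},\frac{h_1}2\Big\},\qquad T_*=\ts(h_*).
\]
Then $\alpha T\le a/(8\nu)$. For an integer $N$, to be fixed later, define
\begin{equation}\label{Gamma}
\Gamma=\max_{0\le t\le T}\ \max_{1\le j\le N}\ e^{-\alpha t}[v_j(t)]^{1/j},
\end{equation}
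and let $t_*$ be a time at which the maximum is attained.

\begin{Lem}\label{Lem-wj}
For small $\nu$, we have $\Gamma\ge e^{a/(4\nu)}$ and $t_*>T_*$. Moreover,
\begin{equation}\label{wj}
\|w_j(t)\|_{H^m}\le C_{N,m}\,h(t)\,(\Gamma e^{\alpha t})^j\qquad\text{for }0\le t\le T,\ j\le N,\ m\ge0.
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{crude-m} and induction on $j$, $\|w_j(t)\|_{H^m}\le C\nu^{-C}e^{jC_0h(t)/\nu}$, with $C$ depending on $j$ and $m$. Hence
\begin{equation}\label{early}
\|w_j(t)\|_{H^m}\lesssim e^{ja/(16\nu)}\qquad\text{for }t\le T_*.
\end{equation}
On $[T_*,T]$ we apply \eqref{comp-m} to each Fourier mode. By \eqref{Gamma},
\[
\|e^{-|y|}v_j\|_{L^2}\lesssim[v_j]\le(\Gamma e^{\alpha t})^j.
\]
For $j=1$, together with Proposition \ref{Prop-lin}, this gives
\[
e^{a/(2\nu)}\lesssim\|w_1(T)\|_{L^2}\lesssim e^{\alpha T}\big(e^{a/(16\nu)}+\Gamma\big).
\]
Thus $\Gamma\ge e^{a/(4\nu)}$. Now \eqref{early} shows that $t_*>T_*$. Since $h\gtrsim\nu$, it also proves \eqref{wj} for $t\le T_*$.

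For $t\ge T_*$ we have $h\sim1$, and we argue by induction on $j$, for all $m$ at once. If \eqref{wj} holds for the indices below $j$, then $\|f_j\|_{H^m}\lesssim(\Gamma e^{\alpha t})^j$. Estimate \eqref{comp-m} then gives \eqref{wj} for $j$.
\end{proof}

\textit{Ansatz.} We set
\[
\tilde w=(\tilde\phi,\tilde\zeta)=\sum_{j=1}^N\e^jw_j,\qquad r=\p_t\tilde w-\mathbf A\tilde w-\mathbf N(t,\tilde w).
\]

\begin{Lem}\label{Lem-ansatz}
There exist $c_N,C_N>0$ with the following property. For every $\delta>0$ that is small in terms of $N$, and all small $\nu$, there is $\e\in(0,e^{-a/(4\nu)}]$ such that, for $0\le t\le t_*$,
\[
\|\tilde w\|_{W^{2,\infty}}\le\tfrac12,\qquad \|r(t)\|_{L^\infty}\le C_N\delta^{N+1}e^{-(N+1)\alpha(t_*-t)},\qquad [\tilde\zeta_d(t_*)]\ge c_N\delta^N.
\]
\end{Lem}

\begin{proof}
Take $\e=\theta\delta/(\Gamma e^{\alpha t_*})$ with $\theta\in\{\frac1N,\frac2N,\dots,1\}$. By \eqref{wj},
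\[
\e^j\|w_j(t)\|_{W^{2,\infty}}\le C_Nh(t)\big(\delta e^{-\alpha(t_*-t)}\big)^j.
\]
This gives the first bound. The second follows from Taylor's formula, since $-r$ is the remainder of order $N+1$ in the expansion of $\mathbf N(t,\tilde w)$. Here the factor $h(t)$ compensates for the coefficient $\nu U_{yy}=O(1/h)$.

Finally, $\tilde\zeta_d(t_*)=\sum_j\theta^jV_j$, where $V_j=\delta^j(\Gamma e^{\alpha t_*})^{-j}v_j(t_*)$. By the definition of $t_*$, $\max_j[V_j]\ge\delta^N$. The $N\times N$ Vandermonde matrix $(\theta^j)$ is invertible. Hence $[\tilde\zeta_d(t_*)]\ge c_N\delta^N$ for at least one of the $N$ values of $\theta$.
\end{proof}

We compare exact solutions with the ansatz by a weighted version of the relative energy \cite{Dafermos,FJN}. Put $\tilde\rho=1+\tilde\phi$, $\tilde\uv=U\E_1+\tilde\zeta$, $\vv=\uv-\tilde\uv$ and $Q=p/(\gamma-1)$. Write $F(\rho|\tilde\rho)=F(\rho)-F(\tilde\rho)-F'(\tilde\rho)(\rho-\tilde\rho)$, and define
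\[
\mathfrak e=\tfrac12\rho|\vv|^2+Q(\rho|\tilde\rho),\qquad \mathcal E=\int_{\R^d}e^{-\langle x\rangle}\mathfrak e\,dx.
\]

\begin{Lem}\label{Lem-rel}
Suppose that $\|\tilde w\|_{W^{2,\infty}}\le\frac12$, $K^{-1}\le\rho\le K$ and $|\zeta|\le K$. Then $\mathcal E\sim[w-\tilde w]^2$, and
\begin{equation}\label{rel}
\tfrac d{dt}\mathcal E\le C(K)\big(h^{-1}\mathcal E+\|r\|_{L^\infty}\mathcal E^{1/2}\big).
\end{equation}
The constants do not depend on $N$ or $\nu$.
\end{Lem}

\begin{proof}
With $r=(r_0,\mathbf r)$, the equations give
\begin{equation}\label{rel-id}
\begin{aligned}
\p_t\mathfrak e+\dv\big(\mathfrak e\uv+(p(\rho)-p(\tilde\rho))\vv\big)={}&-\rho(\vv\cdot\nabla\tilde\uv)\cdot\vv-p(\rho|\tilde\rho)\dv\tilde\uv+\nu\vv\cdot\Lc\vv\\
&+\nu(1-\rho/\tilde\rho)\vv\cdot\Lc\tilde\uv-\rho\vv\cdot\mathbf r-Q''(\tilde\rho)(\rho-\tilde\rho)r_0.
\end{aligned}
\end{equation}
Multiply by $e^{-\langle x\rangle}$ and integrate. The flux is bounded by $C(K)\mathfrak e$. Integration by parts and Young's inequality give $\nu\int e^{-\langle x\rangle}\vv\cdot\Lc\vv\,dx\lesssim\nu[\vv]^2$. Since $|\nabla\tilde\uv|+\nu|\nabla^2\tilde\uv|\lesssim h^{-1}$ and $h\le1$, we obtain \eqref{rel}.
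\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-key}]
Let $C_2=C(2)$ be the constant in \eqref{rel} for $K=2$. Fix $N$ with $N\alpha\ge C_2/h_*$. Take $\e$ from Lemma \ref{Lem-ansatz}, and put
\[
g=\tilde w(0)=\e\re(e^{ix_1}g_1).
\]
For $L\ge2L_1$, this function has the stated properties. Also $t_*>T_*\gtrsim\nu^{-1}$.

Let $w$ satisfy i)--iii). Then $\mathcal E(0)\le C_Ke^{-L/(2\nu)}$. On $[0,K\nu]$ we use \eqref{rel} with the constant $C(K)$. Because $h\gtrsim\nu$, this interval costs only a factor depending on $K$. On $[K\nu,t_*]$ we use the constant $C_2$, together with \eqref{int-h} and $h(t_*)\ge h_*$. This gives
\begin{align*}
\mathcal E(t_*)^{1/2}\le{}&C_Ke^{C_2t_*/h_*}\Big(e^{-L/(4\nu)}+\nu\sup_{t\le K\nu}\|r\|_{L^\infty}\Big)\\
&+C_2\int_0^{t_*}e^{C_2(t_*-t)/h_*}\|r(t)\|_{L^\infty}\,dt.
\end{align*}
Fix $L\ge2C_2/h_*$. Since $t_*\le1/(4\nu)$, the first line tends to $0$ as $\nu\to0$, by Lemma \ref{Lem-ansatz} and the choice of $N$. For the same reason, the second line is at most $C_N'\delta^{N+1}$. Therefore
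\[
\|\zeta_d(t_*)\|_{L^\infty}\gtrsim[\zeta_d(t_*)]\ge c_N\delta^N-C_N''\delta^{N+1}-o(1).
\]
Only the term $o(1)$ depends on $K$. We fix $\delta$ so small that $C_N''\delta\le c_N/2$, and the theorem follows.
\end{proof}

\section{Transition Times}\label{Sec5}

We return to the normalized variables, and write $g_\nu$ for the function in Theorem \ref{Thm-key}. Set $\delta_0=\frac12\min\{\delta_1,\delta_2,1\}$. By Lemma \ref{Lem-cont} and continuity, if $\|w_0\|_\infty<\delta_0$ and $\Tc(w_0)<\infty$, then $\Tc(w_0)<T_{\max}$ and $\|w(\Tc(w_0))\|_\infty=\delta_0$. In the first two proofs we take $\Lambda_*=\Lambda$, so that \eqref{stand} holds for small $\nu$.

\begin{proof}[Proof of Theorem \ref{Thm1}]
1) Let $Y=\|w\|_{H^3}^2$, and use \eqref{pert} with $\nu=1$. The acoustic part is skew-symmetric, and $|\p_y^jU|\lesssim(t+\Lambda)^{-1/2}$ for $1\le j\le5$. As long as $Y$ is small, the usual product and commutator estimates give
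\[
|(\mathbf N,w)_{H^3}|\lesssim Y^{1/2}\big(Y+\|\nabla\zeta\|_{H^3}^2\big).
\]
Here one integrates by parts in the transport term of the density equation, and once in the highest order terms of the velocity equation. The dissipation absorbs the last term, so
\[
Y'\le C\big((t+\Lambda)^{-1/2}+Y^{1/2}\big)Y.
\]
If $Y(0)\le\e^2$, then $Y(t)\le\e^2\exp(2C\sqrt t+C\sqrt\e\,t)$ as long as $Y\le\e$. For $t\le c\log^2(1/\e)$, with $c$ and $\e$ small, this is at most $\e/2$. The claim follows by continuity and the Sobolev embedding. The estimate is uniform in $\Lambda\ge\Lambda_*$.

2) Put
\begin{equation}\label{data}
w_0^\nu(x)=\big(1-\chi(\nu^2|x|/L)\big)g_\nu(\nu x).
\end{equation}
This function is supported in $|x|\le2L\nu^{-2}$. For each $m$ and all small $\nu$, it satisfies $\|\langle x\rangle^mw_0^\nu\|_{H^m}\le e^{-a/(6\nu)}$. If $\Tc(w_0^\nu)>t_*/\nu$, then the rescaled solution satisfies i)--iii) of Theorem \ref{Thm-key} with $K=2$. That theorem gives $\|w(t_*/\nu)\|_\infty\ge\delta_1>\delta_0$, a contradiction. Thus $\Tc(w_0^\nu)\le h_1^2/(4\nu^2)$. It remains to choose $\nu=a/(6\log(1/\e))$.
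\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $\mathcal O_n$ be the set of $w_0\in X$ for which there are $\nu<1/n$, in the range of Theorem \ref{Thm-key}, and $x_0\in\R\E_1$ such that
\[
\sup_{|x|\le L\nu^{-2}}|w_0(x_0+x)-g_\nu(\nu x)|<e^{-L/\nu}.
\]
This set is open. It is also dense. Indeed, if $f\in C_c^\infty$, then $f+w_0^\nu(\cdot-3L\nu^{-2}\E_1)$ belongs to $\mathcal O_n$ for small $\nu$, and it tends to $f$ in the Schwartz space as $\nu\to0$. By Baire's theorem, $\mathcal G=\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set.

Let $w_0\in\mathcal G$, and suppose that the solution is global with $\limsup_{t\to\infty}\|w(t)\|_\infty<\frac12$. Then there is one $K$ for which the rescaled solution satisfies ii) and iii) for every $\nu$. After a translation in $x_1$, condition i) holds along a sequence $\nu\to0$. Hence $\|u_d(t_*/\nu)\|_{L^\infty}\ge\delta_1$ along this sequence, and $t_*/\nu\to\infty$.
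\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The normalized value of $\Lambda$ is $\bar\rho c_s^2\Lambda/\mu\ge\bar\rho c_s^2=:\Lambda_*$. The normalization changes Sobolev norms only by powers of $\mu$, which are absorbed by the exponentials.

In 1), the physical time $1$ becomes $\bar\rho c_s^2/\mu$, so the lower bound follows from Theorem \ref{Thm1}, 1). For the upper bound, use \eqref{data} with $\nu^2=h_1^2\mu/(4\bar\rho c_s^2)$. Then $h(0)=h_1\sqrt\Lambda\le h_\flat$ if $c$ is small.

In 2), take $\nu=2\pi\mu/(\bar\rho c_s)$, so that the rescaled period is $2\pi$. Then $h(0)=4\pi\sqrt{\mu\Lambda/\bar\rho}\le h_\flat$ if $c$ is small. We use $g_\nu$ itself as the rescaled initial perturbation.
\end{proof}

\appendix

\section{Long-Wave Spectrum}

\begin{proof}[Proof of Lemma \ref{Lem-spec}]
Write $s=i(M-c)$ with $\im c>0$, and set
\[
\eta=y/h,\qquad V=M\erf\eta-c,\qquad V_\pm=\pm M-c,\qquad \kappa_\pm=(1-V_\pm^2)^{1/2},\qquad \Xi_\pm=\kappa_\pm/V_\pm^2,
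\]
where $\re\kappa_\pm>0$. With $v=iV\xi$ and $u=-\phi/V-U_y\xi$, the equation $\A_hw=sw$ becomes
\begin{equation}\label{Ray}
\phi_\eta=hV^2\xi,\qquad \xi_\eta=h(V^{-2}-1)\phi.
\end{equation}
At each end there is a unique decaying solution, up to a factor, and $s$ is an eigenvalue exactly when the two are proportional. For an eigenfunction, integration by parts gives $\int V^2\mathfrak q\,dy=\|\phi\|^2$, with $\mathfrak q=|V|^{-4}(|\phi_y|^2+|\phi|^2)$. The imaginary and real parts yield $\int(U^2-|c|^2)\mathfrak q\,dy>0$. Thus $|c|<M$, which is Eckart's semicircle bound \cite{Eckart}.

\textit{Step 1. A contour.} For $0\le\tau\le1/(2\langle r\rangle)$,
\[
\im\erf(r-i\tau)=-\frac2{\sqrt\pi}\int_0^\tau e^{\tau'^2-r^2}\cos(2r\tau')\,d\tau'\le-\frac{\tau}{2}e^{-r^2}.
\]
So $V$ has no zero between the real axis and the contour $\eta(r)=r-i/(2\langle r\rangle)$, and we may solve \eqref{Ray} along this contour. Put $\mathfrak g(r)=e^{-r^2}/\langle r\rangle$. On the contour, $\im V\lesssim-\mathfrak g$, and $|V-V_\pm|\lesssim\mathfrak g$ for $\pm r\ge0$. Consequently, uniformly in $\im c\ge0$ and $|c|\le M$,
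\begin{equation}\label{Vsim}
|V|\sim\mathfrak m(r):=|V_+|+\mathfrak g(r)\qquad\text{for }r\ge0,
\end{equation}
and similarly for $r\le0$.

\textit{Step 2. Location of the eigenvalues.} Let $\im c\ge h^2$ and $R=3\sqrt{\log(1/h)}$. For $r\ge R$, the vector $(\phi/V_+^2,\xi)$ solves a system with matrix
\[
h\begin{pmatrix}0&1\\\kappa_+^2&0\end{pmatrix}+O(\mathfrak g(r)/h),
\]
and $\mathfrak g(R)\le h^9$. A Volterra iteration from $+\infty$ gives a decaying solution, analytic in $c$, with $(\phi/V_+^2,\xi)=(1,-\kappa_+)+O(hR)$ at $r=R$.

On $[0,R]$, put $n(r)=|\phi|/\mathfrak m^2+|\xi|$. Since $\mathfrak m$ is decreasing and bounded, \eqref{Ray} and \eqref{Vsim} give $n(r)\lesssim1+h\int_r^Rn$. Hence $n\lesssim1$, and $(\phi,\xi)=(V_+^2,-\kappa_+)+O(hR)$ at $r=0$. Likewise, the solution decaying at $-\infty$ equals $(V_-^2,\kappa_-)+O(hR)$ there. Their determinant is
\begin{equation}\label{det}
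V_+^2\kappa_-+V_-^2\kappa_++O\big(h\sqrt{\log(1/h)}\big).
\end{equation}
The leading term extends continuously to the closed half-disc. At its zeros,
\[
(V_+^2-V_-^2)(V_+^2+V_-^2-V_+^2V_-^2)=0.
\]
In $|c|\le M$ this means that $c=0$ or $c=\pm c_*$, where
\[
c_*^2=M^2+1-\sqrt{4M^2+1}.
\]
At $\pm c_*$ we have $V_+^{-2}+V_-^{-2}=1$, and so $\Xi_+^2=\Xi_-^2=-(V_+V_-)^{-2}$. As $h\to0$, eigenvalues with $\im c\ge h^2$ can accumulate only at these three points.

If $M<\sqrt2$, then $c_*=i\sigma_*$ with $0<\sigma_*<M$. At this point $\Xi_-=\overline{\Xi_+}$ and $\Xi_+^2<0$, so $\Xi_++\Xi_-=0$. By Hurwitz's theorem, \eqref{det} has a zero tending to $i\sigma_*$. This proves the lemma for $M<\sqrt2$.

\textit{Step 3. Expansion for $M\ge\sqrt2$.} Now $0\le c_*<M-1$. Near $c_0\in\{0,\pm c_*\}$, the functions $\kappa_\pm=\pm i(V_\pm^2-1)^{1/2}$ continue analytically to a full disc, and $|V|\gtrsim1$ on the contour. The Volterra iteration converges on each half of the contour, analytically in $(c,h)$ near $(c_0,0)$. The first iterate gives the following values of $\xi/\phi$ at $r=0$ for the two solutions:
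\[
\mp\Xi_\pm+h\int_{\pm\infty}^{\eta(0)}\big(V^{-2}-1-V^2\Xi_\pm^2\big)d\eta+O(h^2).
\]
Thus the eigenvalues near $c_0$ are the zeros, with $\im c>0$, of an analytic function
\begin{equation}\label{D}
D(c,h)=D_0(c)+hI(c_0)+O(h|c-c_0|+h^2),
\end{equation}
where, with $q(r)=r^{-2}\sqrt{r^2-1}$,
\[
D_0(c)=\Xi_++\Xi_-=i\big(q(M-c)-q(M+c)\big),\qquad I(c_0)=\int\big(V^{-2}-1-V^2\Xi_+^2\big)d\eta.
\]
The integral is taken along the contour. We claim that
\begin{equation}\label{sign}
\re I(c_*)<0,\qquad I(0)<0.
\end{equation}
Assume this for the moment, and note that $q'(r)=(2r^{-2}-1)/(r^3q(r))$.

Let $M>\sqrt2$. At $r=M\mp c_*$, the values of $q$ agree. The two values of $2r^{-2}-1$ are opposite, and the positive one belongs to the smaller $r$. Hence $D_0(c_*)=0$ and $D_0'(c_*)=-iP$ with $P>0$. The unique zero of $D$ near $c_*$ satisfies
\[
\im c=-h\re I(c_*)/P+O(h^2)=:\sigma_*h+O(h^2),\qquad \sigma_*>0.
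\]
The symmetry $c\mapsto-\bar c$ of \eqref{Ray} gives the same result near $-c_*$. At the origin, $D_0'(0)=-2iq'(M)=iP_0$ with $P_0>0$. The zero there is $c=ihI(0)/P_0+O(h^2)$, which lies in the lower half-plane.

Let $M=\sqrt2$. Then $c_*=0$, $q'(M)=0$ and $q'''(M)=9/\sqrt2$. Thus $D_0=-iPc^3+O(c^5)$ with $P>0$. By Rouch\'e's theorem, the three zeros of $D$ near $0$ are asymptotic to the cube roots of $ih|I(0)|/P$. One lies in the lower half-plane. The other two have $\im c=(\sigma_*+o(1))h^{1/3}$, where $\sigma_*=\frac12(|I(0)|/P)^{1/3}$.

In both cases $\re s=\im c$, and $\im s=M-\re c$ tends to $M\mp c_*>1$. Since $\frac12\sigma(h)\ge h^2$ for small $h$, Step 2 shows that there are no other eigenvalues with $\re s\ge\frac12\sigma(h)$. It remains to prove \eqref{sign}.

\textit{Step 4. A concavity property.} Put $\theta=\erf\eta$, and let a dot denote $d/d\eta$. The function $H(\theta)=(1-\theta^2)/\dot\theta$ is even and positive on $(-1,1)$, and it vanishes at $\pm1$. We claim that $H''<0$. Using $\ddot\theta=-2\eta\dot\theta$, we find
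\[
H''=-\frac{2(1+4\eta^2)}{\dot\theta^3}F_1,\qquad F_1=\frac{4\eta\theta\dot\theta+\dot\theta^2}{1+4\eta^2}-(1-\theta^2),
\]
and
\[
\dot F_1=\frac{\dot\theta F_2}{(1+4\eta^2)^2},\qquad F_2=(6-8\eta^2)\theta-8\eta\dot\theta,\qquad \dot F_2=-16\eta\theta+(8\eta^2-2)\dot\theta.
\]
For $\eta>0$ we have $\theta\ge\eta\dot\theta$, so $\dot F_2<0$. Since $F_2(0)=0$, it follows that $\dot F_1<0$. Since $F_1(+\infty)=0$, we conclude that $F_1>0$, as claimed.

\textit{Step 5. Proof of \eqref{sign}.} Put $k=c_*/M\in[0,1)$. At $c=c_*$, the integrand of $I$ equals $(V^2-V_+^2)(V^2-V_-^2)/(VV_+V_-)^2$. We move the contour back to the real axis, passing below the pole, and change variables to $\theta$. This gives
\[
I(c_*)=-\frac{M^2}{V_+^2V_-^2}\,\mathcal J,\qquad \mathcal J=\int_{-1}^1H(\theta)\Big(1-\frac{2k}{\theta-k-i0}-\frac{1-k^2}{(\theta-k-i0)^2}\Big)d\theta.
\]
Since $H$ is even and $H'(0)=H(\pm1)=0$, integration by parts gives
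\begin{align*}
\int_{-1}^1H\,d\theta&=\int_0^1(-H'')(1-\theta^2)\,d\theta,\\
\re\int_{-1}^1\frac{H\,d\theta}{\theta-k-i0}&=\int_0^1(-H')\log\frac{|\theta-k|}{\theta+k}\,d\theta\le0,\\
\re\int_{-1}^1\frac{H\,d\theta}{(\theta-k-i0)^2}&=\int_0^1H''\log\frac{1-k^2}{|\theta^2-k^2|}\,d\theta.
\end{align*}
Using $\log x\ge1-1/x$, we obtain
\[
\re\mathcal J\ge\int_0^1(-H'')\big(2-\theta^2-k^2-|\theta^2-k^2|\big)d\theta=2\int_0^1(-H'')\big(1-\max\{\theta,k\}^2\big)d\theta>0.
\]
At $c=0$ we have $\Xi_+^2=(1-M^2)/M^4$, and
\[
I(0)=M^{-2}\int_{-1}^1H(\theta)\big((\theta-i0)^{-2}-(M^2-1)\big)d\theta.
\]
This number is real because $H'(0)=0$. It is negative by the third identity above with $k=0$. This proves \eqref{sign} and the lemma.
\end{proof}

\section{A Continuation Criterion}

\begin{proof}[Proof of Lemma \ref{Lem-cont}]
We adapt the effective velocity argument of \cite{SWZ} to the shear background. We use the normalized variables and suppose that $T_{\max}<\infty$. Implicit constants may depend on $T_{\max}$ and on the data. Identity \eqref{rel-id} with $\tilde w=0$ bounds $w$ in $L^2$, and hence in $L^4$. Put
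\[
P=p(\rho)-p(1),\qquad \Psi=(1-(1+b)\Delta)^{-1}\nabla P,\qquad W=\zeta+\Psi.
\]
Since $\Lc\Psi=\Psi-\nabla P$, the momentum equation becomes
\[
W_t-\Lc W=-\phi W_t+\rho\Psi_t-\Psi-\rho\uv\cdot\nabla\zeta-(\rho U_y\zeta_d+\phi U_{yy})\E_1.
\]
We have $P_t=-\dv(P\uv)+(P-\rho p'(\rho))\dv\zeta$. The Mikhlin multiplier theorem therefore gives
\[
\|\Psi\|_{W^{1,4}}\lesssim1,\qquad \|\Psi_t\|_{L^4}\lesssim1+\|\nabla W\|_{L^4}.
\]
By interpolation, the right side of the equation for $W$ is bounded in $L^4$ by $\delta_2\|(W_t,\nabla^2W)\|_{L^4}+C$. Now apply the maximal $L^4$ regularity of $\p_t-\Lc$. Its constant is independent of the time interval and, by scaling, of the period. For small $\delta_2$ we get $W\in L^4(0,T_{\max};W^{2,4})$.

Let $Y=e+\|\nabla\phi\|_{L^4}$. The function $\nabla\Psi$ is a multiplier of order zero applied to $P\in L^2\cap L^\infty$. Hence $\|\nabla^2\Psi\|_{L^4}\lesssim Y$, and the logarithmic Sobolev inequality gives $\|\nabla\Psi\|_{L^\infty}\lesssim\log Y$. Differentiating the continuity equation, we obtain
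\[
Y'\lesssim(1+\|\nabla\zeta\|_{L^\infty})Y+\|\nabla^2\zeta\|_{L^4}\lesssim(1+\|W\|_{W^{2,4}})\,Y\log Y.
\]
So $Y$ is bounded, and $\nabla\zeta\in L^4(0,T_{\max};L^\infty)$.

Finally, we estimate \eqref{pert} in $H^3$. The commutator $[\nabla^3,\zeta\cdot\nabla]\phi$ in $L^2$, the product $\phi\dv\zeta$ in $H^3$, and the product $\rho^{-1}\phi\Lc\zeta$ in $H^2$ are all bounded, by Moser's inequality, by
\[
C\big(\|\phi\|_{L^\infty}\|\nabla\zeta\|_{H^3}+\|\nabla\zeta\|_{L^\infty}\|\phi\|_{H^3}\big).
\]
For small $\delta_2$, the dissipation absorbs the first part. The other nonlinear terms of the velocity equation are $O(\|w\|_{H^3})$ in $H^2$. Thus
\[
\tfrac d{dt}\|w\|_{H^3}^2\lesssim(1+\|\nabla\zeta\|_{L^\infty}^2)\|w\|_{H^3}^2.
\]
The $H^3$ norm stays bounded and the density stays away from zero, so the solution extends beyond $T_{\max}$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
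\bibitem{AM} M. Artola and A. Majda, Nonlinear development of instabilities in supersonic vortex sheets. I. The basic kink modes, \emph{Phys. D} 28 (1987).
\bibitem{BDB} W. Blumen, P. G. Drazin and D. F. Billings, Shear layer instability of an inviscid compressible fluid. Part 2, \emph{J. Fluid Mech.} 71 (1975).
\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.
\bibitem{CS1} J.-F. Coulombel and P. Secchi, The stability of compressible vortex sheets in two space dimensions, \emph{Indiana Univ. Math. J.} 53 (2004).
\bibitem{CS2} J.-F. Coulombel and P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).
\bibitem{Dafermos} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979).
\bibitem{DD} P. G. Drazin and A. Davey, Shear layer instability of an inviscid compressible fluid. Part 3, \emph{J. Fluid Mech.} 82 (1977).
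\bibitem{Eckart} C. Eckart, Extension of Howard's circle theorem to adiabatic jets, \emph{Phys. Fluids} 6 (1963).
\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.
\bibitem{FJN} E. Feireisl, B. J. Jin and A. Novotn\'y, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier--Stokes system, \emph{J. Math. Fluid Mech.} 14 (2012).
\bibitem{FM} J. A. Fejer and J. W. Miles, On the stability of a plane vortex sheet with respect to three-dimensional disturbances, \emph{J. Fluid Mech.} 15 (1963).
\bibitem{Grenier} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{HLWX} F. Huang, R. Li, X. Wu and L. Xu, Nonlinear stability of planar contact waves for the 3-D compressible Navier--Stokes equations in the whole space, arXiv:2611.09485.
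\bibitem{HXXY} F. Huang, Z. Xin, L. Xu and Q. Yuan, Nonlinear asymptotic stability of compressible vortex sheets with viscosity effects, arXiv:2308.06180.
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, \emph{J. Math. Kyoto Univ.} 20 (1980).
\bibitem{Miles} J. W. Miles, On the disturbed motion of a plane vortex sheet, \emph{J. Fluid Mech.} 4 (1958).
\bibitem{Paddick} M. Paddick, Stability and instability of Navier boundary layers, arXiv:1103.5009.
\bibitem{Ransford} T. Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.
\bibitem{Robbiano} L. Robbiano, Fonction de co\^ut et contr\^ole des solutions des \'equations hyperboliques, \emph{Asymptotic Anal.} 10 (1995).
\bibitem{SWZ} Y. Sun, C. Wang and Z. Zhang, A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations, \emph{J. Math. Pures Appl.} 95 (2011).
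\bibitem{Tam} C. K. W. Tam, Excitation of instability waves in a two-dimensional shear layer by sound, \emph{J. Fluid Mech.} 89 (1978).
\bibitem{WWWZ} C. Wang, Y. Wang, W. Wu and Z. Zhang, Long-wave spectral instability of shear layers for the compressible Euler equations, arXiv:2608.15730.
\bibitem{YZ} Q. Yuan and W. Zhao, Global nonlinear stability of vortex sheets for the Navier--Stokes equations with large data, arXiv:2507.09359.
\end{thebibliography}

\end{document}
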